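# Real moments from integer ratios: the Keating–Snaith and joint moment conjectures for all positive exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riemann Hypothesis (RH) and a weak form of the Ratios Conjecture, which involves only integer powers of ζ, imply the Keating–Snaith conjecture for every real k>0, with the exact constant. They also imply the joint moment conjectures of Hughes and of Assiotis–Gunes–Keating–Wei, and the Hughes–Keating–O'Connell conjecture, for all positive real exponents. Unconditionally, we prove the Keating–Snaith asymptotic for all positive real moments of quadratic L-functions over $\mathbb F_q[x]$, when $q$ and the genus tend to infinity at arbitrary relative rates.

## 1. Introduction

Throughout, $k>0$ is real, $L=\log T$, $E_t$ is the average over $t\in[T,2T]$, and $G$ is Barnes' function. Write $\zeta(s)^k=\sum d_k(n)n^{-s}$ and
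$$\mathfrak a_k=\prod_p(1-1/p)^{k^2}\sum_{j\ge0}d_k(p^j)^2p^{-j}.$$
Keating and Snaith [KS1] conjectured that
$$\frac1T\int_0^T|\zeta(\tfrac12+it)|^{2k}dt\sim \mathfrak a_k\frac{G(1+k)^2}{G(1+2k)}L^{k^2}.\tag{1}$$
Hughes [Hu] extended this to joint moments with the first derivative. Assiotis, Gunes, Keating and Wei [AGKW] solved the random matrix problem for any number of derivatives and arbitrary positive exponents, and conjectured the corresponding formulas for ζ.

### Previous results

Formula (1) is known only for $k=1$ (Hardy–Littlewood) and $k=2$ (Ingham). For other $k$ the best results give the order of magnitude. The lower bound is unconditional [RS, HS]. The upper bound is unconditional for $k\le2$ [HRS] and holds on RH for all $k$ [So, Ha]. See [CH] for bounds on joint moments and [NW] for real moments of $\zeta'$ off the critical line.

The heuristic derivation of (1) in [GHK] assumes a splitting conjecture, which Heap [He] proved on RH up to constants. The Ratios Conjecture [CFZ] is known to give integer moments and the correlations of zeros [CS1, CS2]. To my knowledge, (1) has not been deduced from these conjectures on ratios or zeros for any non-integer $k$. The difficulty is that each moment is dominated by its own set of $t$, of density zero.

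For quadratic L-functions of genus $g$ over $\mathbb F_q[x]$, all moments are known as $q\to\infty$ with $g$ fixed [KaS]. As $g\to\infty$, each integer moment is known for $q$ large [BDPW, MPPRW], as are ratios at a fixed distance from the critical line [W]. For real moments the order of magnitude is known [GZ].

### The hypothesis

A *list* $\boldsymbol\alpha$ is a finite family of pairs $(\alpha,\kappa)$, each consisting of a complex shift and a real exponent. For two lists put
$$g_p(w)=\prod_{(\alpha,\kappa)\in\boldsymbol\alpha}(1-wp^{-1/2-\alpha})^{-\kappa}\prod_{(\beta,\kappa')\in\boldsymbol\beta}(1-w^{-1}p^{-1/2-\beta})^{-\kappa'},$$
$$\mathcal A=\prod_p\Big(\int g_p\Big)\prod_{\boldsymbol\alpha,\boldsymbol\beta}(1-p^{-1-\alpha-\beta})^{\kappa\kappa'},\qquad 
\mathcal D(\boldsymbol\alpha,\boldsymbol\beta)=\mathcal A\prod_{\boldsymbol\alpha,\boldsymbol\beta}\zeta(1+\alpha+\beta)^{\kappa\kappa'}.$$
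Here $\int$ is the mean over $|w|=1$. The product $\mathcal A$ is holomorphic and bounded when all shifts have real part greater than $-1/5$.

A *swap* $\sigma$ selects equally many shifts of exponent $+1$ from each list and moves them to the other list with their signs changed. We call the new lists $\boldsymbol\alpha^\sigma,\boldsymbol\beta^\sigma$, and write $\ell(\sigma)$ for the sum of the selected shifts.

**Hypothesis RC.** There is $\delta\in(0,1/9]$ with the following property. Fix $r\ge1$ and distinct $a_1,\dots,a_r,b_1,\dots,b_r\in(0,1)$, and put
$$\mathcal R(t)=\prod_{j=1}^r\frac{\zeta(\frac12+it+a_j/L)\,\zeta(\frac12-it+b_j/L)}{\zeta(\frac12+it+1/L)\,\zeta(\frac12-it+1/L)}.$$
Let $\boldsymbol\alpha$ consist of $(\alpha_0,1)$, the $(a_j/L,1)$, and $r$ copies of $(1/L,-1)$. Define $\boldsymbol\beta$ likewise from $\beta_0$ and the $b_j$. Then
$$E_t\big[\zeta(\tfrac12+it+\alpha_0)\zeta(\tfrac12-it+\beta_0)\mathcal R(t)\big]=\sum_\sigma E_t\big[(t/2\pi)^{-\ell(\sigma)}\big]\mathcal D(\boldsymbol\alpha^\sigma,\boldsymbol\beta^\sigma)+O(T^{-\delta}),$$
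uniformly for $\Re\alpha_0=\Re\beta_0=1/8$ and $|\Im\alpha_0|,|\Im\beta_0|\le T^\delta$.

This is a special case of the Ratios Conjecture [CFZ], within its standard range of shifts [CS1, §2.1]. That conjecture predicts the much smaller error $T^{-1/2+\varepsilon}$.

### Results

Let $\|F\|_R=\max_{|u|\le R}|F(u)|$. A *local functional of degree $2k$* is a continuous complex function $H$ on the disc algebra of some disc $|u|\le R$, satisfying $H(cF)=|c|^{2k}H(F)$ for all $c\in\mathbb C$. Necessarily $H(F)\ll\|F\|_R^{2k}$.

For an $N\times N$ unitary matrix $U$, put $\Delta(z)=\det(1-zU)$ and $F_U(u)=\Delta(e^{-u/N})$.

**Theorem 1.** Assume RH and RC. For every real $k>0$ and every local functional $H$ of degree $2k$, the following limits exist and
$$\lim_{T\to\infty}L^{-k^2}E_t\,H\big(u\mapsto\zeta(\tfrac12+it+u/L)\big)=\mathfrak a_k\lim_{N\to\infty}N^{-k^2}\int_{U(N)}H(F_U)\,dU .$$

**Corollary 2.** Assume RH and RC.

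(i) Formula (1) holds for every real $k>0$.

(ii) Conjecture 1.8 of [AGKW] holds for all positive exponents. That is, let $n_j\ge0$ be finitely many integers, let $h_j>0$ be real, and put $k=\sum h_j$ and $b=2\sum n_jh_j$. Then Hardy's function satisfies
$$\frac1T\int_0^T\prod_j|\mathcal Z^{(n_j)}(t)|^{2h_j}dt\sim \mathfrak a_k\frac{G(1+k)^2}{G(1+2k)}\,2^{-b}\,\mathbb E\Big[\prod_j|\mathsf Y_{n_j}(k)|^{2h_j}\Big]L^{k^2+b},$$
where the $\mathsf Y_n(k)$ are the random variables of [AGKW, Definition 1.3]. The same holds for $\zeta^{(n_j)}(\frac12+it)$, with $\mathsf Y_n$ replaced by $\sum_m(-i)^m\binom nm\mathsf Y_{n-m}$. All these constants are positive.

(iii) The conjecture of [HKO] holds for every real $k>0$:
$$\sum_{0<\gamma\le T}|\zeta'(\tfrac12+i\gamma)|^{2k}\sim\frac{TL}{2\pi}\,\mathfrak a_k\frac{G(2+k)^2}{G(3+2k)}L^{k(k+2)}.$$

The next theorem is unconditional. Let $q$ be an odd prime power, and let $E_d$ be the average over monic squarefree $d\in\mathbb F_q[x]$ of degree $2g+1$. Write $L(s,\chi_d)=\det(1-q^{1/2-s}\Theta_d)$ with $\Theta_d\in USp(2g)$.

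**Theorem 3.** For every real $k>0$ and every local functional $H$ of degree $2k$,
$$E_dH(F_{\Theta_d})=\int_{USp(2g)}H(F_U)\,dU+o(g^{2k^2+k})\qquad\text{as }\min(q,g)\to\infty .$$
In particular, by the matrix integral evaluated in [KS2], for every real $\kappa>0$,
$$E_d\,L(\tfrac12,\chi_d)^\kappa\sim 2^{\kappa^2/2}\frac{G(1+\kappa)\sqrt{\Gamma(1+\kappa)}}{\sqrt{G(1+2\kappa)\Gamma(1+2\kappa)}}\;g^{\kappa(\kappa+1)/2}.$$

Here $q$ may grow arbitrarily slowly with $g$. We do not treat fixed $q$ or negative exponents, and we obtain no rates of convergence.

### Method

We weight the random function $F(u)=\zeta(\frac12+it+u/L)$ by $|F(1)|^{2k}$ and study $F/F(1)$. This follows the spirit of the change of measure in [AGKW] and the limiting functions of [CNN].

A truncation of the Dirichlet series of $\zeta^k$, as used by Heath-Brown [HB], approximates $\zeta^k$ poorly at this scale. However, it is itself a continuous homogeneous functional of $F$, so it can serve as a weight and be divided out after passing to the limit. On RH the ratios $F(a)/F(1)$, $0\le a\le1$, are bounded, so their integer moments determine the limiting measure.

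## 2. A transfer principle

Let $\mathcal C$ consist of $0$ and the entire functions $F$ that have no zeros in $\Re u>0$ and satisfy $\Re(F'/F)\ge-1$ on $(0,\infty)$. By Hurwitz's theorem, $\mathcal C$ is closed under locally uniform convergence. Every nonzero $F\in\mathcal C$ satisfies
$$|F(a)/F(1)|\le e\qquad(0\le a\le1).\tag{2}$$

Given random nonzero $F_n\in\mathcal C$ and constants $M_n>0$, write $\langle H\rangle_n=\mathbb E H(F_n)/M_n$. Put $x^-=\max(-x,0)$ and
$$I(F)=\int_{\mathbb R}|F(1+iy)|^{2k}(1+y^2)^{-2k-1}dy .$$
We call the sequence *tame* if:

* **(T1)** $\langle I\rangle_n$ is bounded, and so is $\langle\|F\|_R^{2k}\rangle_n$ for each $R$.
* **(T2)** $\displaystyle\lim_{A\to\infty}\limsup_n\big\langle|F(1)|^{2k}\big(\Re\tfrac{F'}F(A)\big)^-\big\rangle_n=0$.

Fix $0<\eta<1/2$ and a smooth $\varphi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\eta/2]$ and to $0$ on $[\eta,\infty)$. For an integer $A\ge2$ put
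$$\psi(w)=-\int\varphi'(y)e^{wy}dy,\qquad d\varrho(u)=\frac{\psi(u-A)\,du}{2\pi i\,(u-A)}.$$
The function $\psi$ is entire, decays faster than any power on vertical lines, and has $\psi(0)=1$. For $c>A$,
$$\int_{\Re u=c}e^{-uy}d\varrho(u)=\varphi(y)e^{-Ay}.\tag{3}$$
For nonzero $F\in\mathcal C$ with $I(F)<\infty$, choose a branch of $F^k$ on $\Re u>0$ and put
$$\Phi_A(F)=F(A)^k+\int_{\Re u=1}F(u)^k\,d\varrho(u).$$
Its modulus does not depend on the branch. Integration by parts gives $\psi(1+iy-A)\ll_j e^{-\eta A/2}(1+|y|)^{-j}$. Hence, by Cauchy–Schwarz and uniformly in $A$,
$$|\Phi_A(F)-F(A)^k|\ll e^{-\eta A/2}I(F)^{1/2}.\tag{4}$$

**Proposition 4.** Suppose two tame sequences satisfy $\langle W\rangle_n-\langle W\rangle'_n\to0$ for all functionals
$$W(F)=|\Phi_A(F)|^2\prod_{j=1}^r\frac{F(a_j)\overline{F(b_j)}}{|F(1)|^2},\tag{5}$$
where $A\ge2$, $r\ge1$, and the $a_j,b_j\in(0,1)$ are distinct. Then $\langle H\rangle_n-\langle H\rangle_n'\to0$ for every local functional $H$ of degree $2k$.

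*Proof.* Put $[F]=I(F)+\sum_{R\ge1}c_R\|F\|_R^{2k}$, with $c_R>0$ so small that $\langle[F]\rangle_n$ and $\langle[F]\rangle'_n$ are bounded. By Montel's theorem and Fatou's lemma, $K=\{F\in\mathcal C:[F]\le1\}$ is compact. Define measures on $K$ by
$$\int f\,d\mu_n=\big\langle [F]\,f(F/[F]^{1/2k})\big\rangle_n,$$
and define $\mu_n'$ likewise. Their masses are bounded, so it suffices to treat a subsequence along which $\mu_n\to\mu$ and $\mu_n'\to\mu'$ weakly.

Let $m,m'$ be the images of $|F(1)|^{2k}\mu$ and $|F(1)|^{2k}\mu'$ under $F\mapsto\xi=F/F(1)$. If $H$ is continuous on $K$ and homogeneous of degree $2k$, then $H(0)=0$ and
$$\langle H\rangle_n=\int H\,d\mu_n\to\int H\,d\mu=\int H\,dm.\tag{6}$$
So it suffices to prove $m=m'$.

The tails of the integral defining $\Phi_A$ are uniformly small on $K$. Together with (2), this shows that $W$ is continuous on $K$ if we set $W(0)=0$. Therefore
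$$\int|\Phi_A(\xi)|^2\prod_j\xi(a_j)\overline{\xi(b_j)}\;d(m-m')=0.$$
By dominated convergence this extends to all $a_j,b_j\in[0,1]$. Since $\xi(1)=1$, it covers every monomial in the bounded variables $\xi(a)$, $0\le a\le1$, and their conjugates. These variables determine the Taylor coefficients of $\xi$ by finite differences, so they generate the Borel σ-algebra. By Stone–Weierstrass, $|\Phi_A|^2m=|\Phi_A|^2m'$.

Thus $m=m'$ outside the set $S$ on which all the $\Phi_A$ vanish. By (T2) and (6), $\int(\Re\frac{\xi'}{\xi}(x))^-dm\to0$ as $x\to\infty$. Integrating over $1\le x\le A$ gives
$$\int A^{-1}(\log|\xi(A)|)^-\,dm\to0.\tag{7}$$
On $S$, (4) gives $\liminf_A A^{-1}(\log|\xi(A)|)^-\ge\eta/2k$. Fatou's lemma now gives $m(S)=0$. Likewise $m'(S)=0$. ∎

We shall also use the following fact. If $f$ is holomorphic on $|u|\le 2R$ and $\|f-1\|_{2R}\to0$, then
$$H(fF)-H(F)=o(\|F\|_{2R}^{2k}).\tag{8}$$
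Indeed, sets bounded in $\|\cdot\|_{2R}$ are precompact in $\|\cdot\|_R$, so $H$ is uniformly continuous on them.

## 3. Tameness

The next lemma is an abstract form of Harper's argument [Ha].

**Lemma 5.** Given $k>0$ and $C\ge1$, there is $\theta_0\in(0,1)$ with the following property. Put $\theta_i=\theta_0e^{-i}$ and $\tau_i=\theta_i^{-3/4}$. Let $Y\ge0$ be a random variable. For $0\le i\le J$, let $Q_i,P_{i0},\dots,P_{ii}$ be real random variables, said to have level $i$ and weight $\theta_i$. Suppose they have counterparts on a model space, with expectation $\mathbb E'$, where different levels are independent. Assume:

(a) $\log Y\le\sum_{i=j}^JP_{ij}+C/\theta_j$ for $0\le j\le J+1$.

(b) $\mathbb E\,\Pi\le C\,\mathbb E'\Pi$ for every nonnegative polynomial $\Pi$ in these variables of weight at most $1/C$.

(c) $\mathbb E'e^{\lambda X}\le e^{C(1+\lambda^2)}$ for each of these variables $X$ and all real $\lambda$.

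(d) $\mathbb E'\exp(2k\sum_{i=j}^JP_{ij})\le M$ for $0\le j\le J+1$.

Then, with constants depending only on $k$ and $C$,
$$\mathbb E\,Y^{2k}\ll M,\qquad \mathbb E\big[Y^{2k};\ |Q_i|>\tau_i\text{ for some }i\ge h\big]\ll e^{-1/\theta_h}M.$$

*Proof.* Let $e_i$ be the Taylor polynomial of $\exp$ of degree $l_i=\lceil(4k+1)\tau_i\rceil$. Then $|e_i(y)-e^y|\le e^{-l_i+3|y|}$, so $e_i(y)=e^y(1+O(e^{-\tau_i}))$ for $|y|\le k\tau_i$. By (c), the same inequality gives
$$\mathbb E'e_i(kP_{ij})^2=(1+O(e^{-\tau_i}))\,\mathbb E'e^{2kP_{ij}}.$$
Hence $\Pi_j=\prod_{i\ge j}e_i(kP_{ij})^2$ satisfies $\mathbb E'\Pi_j\ll M$. Its weight is $O(\theta_0^{1/4})$, which is at most $1/2C$ for small $\theta_0$.

Call level $i$ *bad* if one of its variables exceeds $\tau_i$ in modulus. If no level is bad, (a) gives $Y^{2k}\ll\Pi_0$. By (b), this event contributes $O(M)$.

Suppose $b$ is the largest bad level. With $m=\lfloor1/(4C\theta_b)\rfloor$, (a) gives
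$$Y^{2k}\ll e^{2kC/\theta_{b+1}}\,\Pi_{b+1}\sum_{X\text{ of level }b}(X/\tau_b)^{2m}.$$
Taking $\lambda=\pm\sqrt m$ in (c) gives $\mathbb E'X^{2m}\le(C'm)^m$. By (b) and independence, this event contributes
$$\ll(b+2)\,e^{2keC/\theta_b}(C'\theta_b^{1/2})^mM\le e^{-1/\theta_b}M,$$
if $\theta_0$ is small. Sum over $b\ge0$, or over $b\ge h$. ∎

With $s=\frac12+it$, define the entire function
$$F_t(u)=\zeta(s+u/L)\Big(1+\frac{u}{L(s-1)}\Big).$$

**Proposition 6.** The following sequences are tame.

* **(Z)** On RH: $F_t$ with $t$ uniform in $[T,2T]$, $M=\mathfrak a_kL^{k^2}$, and $T\to\infty$.
* **(U)** $F_U$ with $U$ Haar distributed in $U(N)$, $M=N^{k^2}$, and $N\to\infty$.
* **(H)** $F_{\Theta_d}$ with $M=N^{2k^2+k}$, $N=2g\to\infty$, and $q$ varying arbitrarily.

*Proof.* In each case we verify the hypotheses of Lemma 5, whose first conclusion will give (T1). For fixed $h$ and $A$, we also choose $Q_i$, vanishing for $i<h$, such that
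$$\big(\Re\tfrac{F'}F(A)\big)^-\le\Big|\sum_i\theta_iQ_i\Big|+O(\theta_h)+\omega+o(1),\qquad \omega=\frac{4e^{-A\theta_h/2}}{A\theta_h}.\tag{9}$$
The left side is at most $1$. So Lemma 5, with $Y\asymp|F(1)|$, bounds the limsup in (T2) by $O(\theta_h^{1/4}+\omega+e^{-1/\theta_h})$. Letting $A\to\infty$ and then $h\to\infty$ proves (T2).

*Case (Z).* For $\frac12<\sigma\le2$, Hadamard's formula and RH give
$$\Re\frac{\zeta'}{\zeta}(\sigma+it)+\frac L2+O(1)=\sum_\gamma\frac{\sigma-\frac12}{(\sigma-\frac12)^2+(t-\gamma)^2}\ge0.\tag{10}$$
Since $\zeta'/\zeta$ is bounded for $\sigma\ge2$, we have $F_t\in\mathcal C$ for large $T$.

For $2\le x\le T$, $t\in[T/2,3T]$ and $\frac12\le\sigma\le1$,
$$\log|\zeta(\sigma+it)|\le\Re\sum_{2\le n\le x}\frac{\Lambda(n)}{n^{\sigma+1/\log x+it}\log n}\frac{\log(x/n)}{\log x}+\frac{L}{\log x}+O(1).\tag{11}$$
For $\sigma=\frac12$ this is the main Proposition of [So] with $\lambda=1$. For larger $\sigma$, bound $\log|\zeta(z)(z-1)/z|$ by its Poisson integral over the critical line. Heights outside $[T/4,4T]$ contribute $O(1)$ on both sides.

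Take $Y=|\zeta(\sigma+it)|$, with $t$ uniform in $[T/2,3T]$. A prime has level $i$ if $T^{\theta_{i+1}}<p\le T^{\theta_i}$, and $J$ is the level of $2$. Let $P_{ij}$ consist of the terms $n=p,p^2$ of (11), with $x=T^{\theta_j}$ and $p$ of level $i$. Higher prime powers contribute $O(1)$. This gives (a) for $j\le J$, and $\log Y\le L$ gives it for $j=J+1$.

In the model, the $p^{-it}$ are independent and uniform on the circle. The nonzero frequencies of a polynomial of weight at most $1/4$ are $\gg T^{-1/2}$. Majorize the indicator of $[T/2,3T]$ by $w(t/T)$, where $w\ge0$ is fixed and has compactly supported Fourier transform. This gives (b). Condition (c) is Hoeffding's inequality, since $\sum1/p\ll1$ on each level. In (d), each prime contributes at most $\exp(k^2/p+O(p^{-3/2}))$, so (d) holds with $O(L^{k^2})$.

Thus $\mathbb E\,Y^{2k}\ll L^{k^2}$ uniformly in $\sigma$. The functional equation and subharmonicity now bound $\langle\|F\|_R^{2k}\rangle$. To bound $\langle I\rangle$, use the moment bound for $|y|\le T$ and $F_t(1+iy)\ll y^2$ for $|y|>T$.

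For (9), use Selberg's formula [T, Theorem 14.20] with $x^2=T^{\theta_h}$ and $z=s+A/L$:
$$\frac{\zeta'}{\zeta}(z)=-\sum_{n\le x^2}\frac{\Lambda_x(n)}{n^z}+\frac1{\log x}\sum_\rho\frac{x^{\rho-z}-x^{2(\rho-z)}}{(z-\rho)^2}+O(1),\qquad 0\le\Lambda_x\le\Lambda .$$
The term involving zeros is at most $\omega$ times the sum in (10). That sum is at most $L/2+O(1)$ whenever $\Re\frac{\zeta'}{\zeta}(z)<0$. Let $\theta_iLQ_i$ be the real part of the terms $n=p,p^2$ with $p$ of level $i$. Then (9) holds. The coefficients of $Q_i$ are at most $n^{-1/2}$, so (b) and (c) hold as before.

*Two matrix inequalities.* We have $F_U'/F_U=N^{-1}\sum v/(1-v)$, summed over the eigenvalues $v$ of $e^{-u/N}U$. Also
$$\Re\frac v{1-v}+\frac12=\frac{1-|v|^2}{2|1-v|^2}.\tag{12}$$
Hence $\Re(F_U'/F_U)\ge-\frac12$ on $\Re u>0$, and $F_U\in\mathcal C$.

For $|w|\le1$, $m\ge1$ and $\rho=e^{-2/m}$, we claim that
$$\log|1-w|\le-\Re\sum_{l\le m}\Big(\frac1l-\frac1m\Big)(\rho w)^l+\frac3{2m}.\tag{13}$$
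By the maximum principle we may take $|w|=1$. Put $v=\rho w$. From $|1-v|^2=\rho|1-w|^2+(1-\rho)^2$ and $(1-\rho)^2\ge4\rho/m^2$ we get
$$\log|1-w|\le\log|1-v|+\frac1m-\frac{2\rho}{m^2|1-v|^2}.$$
Moreover,
$$\log(1-v)+\sum_{l\le m}\Big(\frac1l-\frac1m\Big)v^l=-\frac{v}{m(1-v)}+\sum_{l>m}\Big(\frac1m-\frac1l\Big)v^l.$$
The second differences of the coefficients of the last series have absolute sum at most $2/m^2$. That series therefore has modulus at most $2\rho/(m^2|1-v|^2)$. With (12), this proves (13).

Next take $m=\lfloor\theta_hN/2\rfloor$, $c_l=\max(0,\min(1,2-l/m))$ and $|v|=e^{-A/N}$. By (12),
$$\Big|\frac v{1-v}-\sum_{l\ge1}c_lv^l\Big|=\frac{|v^{m+1}-v^{2m+1}|}{m|1-v|^2}\le(\omega+o(1))\Big(\Re\frac v{1-v}+\frac12\Big).\tag{14}$$

*Case (U).* Let $Y=|\Delta(z)|$ with $|z|\le1$. An integer $l$ has level $i$ if $\theta_{i+1}N<l\le\theta_iN$, and $J$ is the level of $1$. Sum (13) over the eigenvalues of $zU$, with $m=\lfloor\theta_jN\rfloor$, and let $P_{ij}$ be the terms of level $i$. With the trivial bound $Y\le2^N$, this gives (a). Put
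$$Q_i=(\theta_iN)^{-1}\Re\sum_{l\text{ of level }i}c_le^{-Al/N}\operatorname{Tr}U^l.$$
Then (14) gives (9).

Model $\operatorname{Tr}U^l/\sqrt l$ by independent standard complex Gaussians. Joint moments of total degree at most $N$ agree exactly, where $\operatorname{Tr}U^l$ has degree $l$ [DE, Theorem 2.1]. This gives (b). Conditions (c) and (d), the latter with $O(N^{k^2})$, are Gaussian computations. Finally, (T1) follows from subharmonicity and $|\Delta(z)|=|z|^N|\Delta(1/\bar z)|$.

*Case (H).* Let $\varpi$ denote monic irreducibles. Separating prime powers in the explicit formula gives
$$-\frac{\operatorname{Tr}\Theta_d^l}{l}=\frac{q^{-l/2}}l\sum_{\deg f=l}\Lambda(f)\chi_d(f)=y_l+\epsilon_l,\tag{15}$$
where $y_l=q^{-l/2}\sum_{\deg\varpi=l}\chi_d(\varpi)$ and $|\epsilon_l|\le\mathbf 1_{2\mid l}/l+2q^{-l/6}$.

Proceed as in (U). In $P_{ij}$, replace each term involving $\epsilon_l$ by this deterministic bound. In $Q_i$, omit these terms, which costs $O(\theta_h)$ in (9).

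In the model $\mathbb E'$, the $\chi_d(\varpi)$ become independent variables $X_\varpi$. Each vanishes with probability $q^{-\deg\varpi}$ and is otherwise $\pm1$ with equal probability. For (b), extend the average by positivity to all monic $d$ of degree $N+1$. This loses a factor at most $3/2$, and these $d$ are exactly equidistributed modulo any polynomial of degree at most $N$. Since $\cosh x\le e^{x^2/2}$, any complex numbers $z_l$ satisfy
$$\mathbb E'\exp\Big(\Re\sum z_ly_l\Big)\le\exp\sum\frac{|z_l|^2}{2l}.\tag{16}$$
This gives (c), and it gives (d) with $O(N^{2k^2+k})$. All constants are independent of $q$. ∎

## 4. Proof of Theorem 1

Take $\eta=\delta/4$ and fix $W$ as in (5). We show that $\langle W\rangle$ has the same limit in cases (Z) and (U). In this section $\boldsymbol\alpha,\boldsymbol\beta$ are the lists of RC with $\alpha_0,\beta_0$ removed.

**Step 1: twisting the ratios.** In RC, a swap that selects $\alpha_0$ or $\beta_0$ contributes $O(T^{-1/8+\varepsilon})$. Indeed, $\Re\ell(\sigma)\ge1/8$. The factors $\zeta^{\pm1}$ involving $\alpha_0$ or $\beta_0$ are evaluated away from the pole, at real part at least $3/4$, so they are $O(T^\varepsilon)$ on RH. The other factors are $L^{O(1)}$. We absorb these swaps into the error term.

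For a remaining swap $\sigma$, define $\mathcal D_\sigma(m,n)$ by inserting $w^{v_p(m)-v_p(n)}$ into each local integral in $\mathcal D(\boldsymbol\alpha^\sigma,\boldsymbol\beta^\sigma)$. Its product of zeta factors is $O(1)$, because the exponents sum to zero and each $L(\alpha+\beta)$ is a fixed nonzero number. Cauchy's estimate on $|w|=p^{\pm(1/2-\varepsilon)}$ then gives
$$\mathcal D_\sigma(m,n)\ll\big(mn/(m,n)^2\big)^{-1/2+2\varepsilon}.$$
For $\kappa>0$ and $\Re\alpha_0=\Re\beta_0=1/8$, comparison of Euler products gives the absolutely convergent expansion
$$\mathcal D\big((\alpha_0,\kappa)\cup\boldsymbol\alpha^\sigma,(\beta_0,\kappa)\cup\boldsymbol\beta^\sigma\big)=\sum_{m,n}\frac{d_\kappa(m)d_\kappa(n)\mathcal D_\sigma(m,n)}{m^{1/2+\alpha_0}n^{1/2+\beta_0}}.\tag{17}$$

Let $V=T^{\delta/2}$ and $m\le T^\eta$. The operator
$$f\mapsto\frac{1}{iV\sqrt\pi}\int_{\Re\alpha=1/8}f(\alpha)\,m^{1/2+\alpha}e^{\alpha^2/V^2}d\alpha$$
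sends $l^{-1/2-\alpha}$ to $(m/l)^{1/2}\exp(-\frac14V^2\log^2(m/l))$. It therefore extracts the $m$th coefficient of a series such as (17), with error $O(T^{-10})$. It also sends $\zeta(\frac12\pm it+\alpha)$ to $m^{\mp it}+O(T^{-10})$, as one sees by moving the contour to $\Re\alpha=1$. The pole and the range $|\Im\alpha|>T^\delta$ contribute negligibly.

Apply this operator to RC in both variables. Since $\mathcal R(t)$ is bounded, we obtain, for $m,n\le T^\eta$,
$$E_t\big[(m/n)^{-it}\mathcal R(t)\big]=\sum_\sigma w_\sigma\mathcal D_\sigma(m,n)+O\big(T^{-\delta}(mn)^{5/8}\big).\tag{18}$$
Here $w_\sigma=E_t(t/2\pi)^{-\ell(\sigma)}$ tends to $e^{-\ell_\sigma}$, where $\ell_\sigma=L\ell(\sigma)$ is independent of $T$.

**Step 2: the limit for ζ.** By (3),
$$D(t):=\sum_m\frac{d_k(m)\varphi(\log m/L)}{m^{s+A/L}}=\int_{\Re u=L}\zeta(s+u/L)^kd\varrho(u).$$
Truncate at $|\Im u|=T^{1/2}$ and use RH to move the contour to $\Re u=1$. This gives $|\Phi_A(F_t)|=|D(t)|+O(T^{-1/3})$. Since $D(t)\ll T^\eta$, we get $W(F_t)=|D(t)|^2\mathcal R(t)+o(1)$.

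Expand $|D(t)|^2$ and use (18). The total error is $O(T^{3\eta-\delta})=o(1)$. By (3) and (17),
$$E_tW(F_t)=\sum_\sigma w_\sigma\iint\mathcal D\big((u/L,k)\cup\boldsymbol\alpha^\sigma,(v/L,k)\cup\boldsymbol\beta^\sigma\big)\,d\varrho(u)d\varrho(v)+o(1).\tag{19}$$
We move both contours from real part $L/8$ to real part $A+1$, crossing no singularity.

For fixed $u,v$, the factor $\mathcal A$ tends to $\mathfrak a_k$, because all shifts tend to $0$ and each list has total exponent $k$. Also $\zeta(1+w/L)\sim L/w$ for fixed $w\neq0$. For $\Re w\ge1$ we have $\zeta(1+w/L)\ll L$ and $1/\zeta(1+w/L)\ll|w|^2/L$. Dominated convergence gives
$$\frac{E_tW(F_t)}{\mathfrak a_kL^{k^2}}\to\sum_\sigma e^{-\ell_\sigma}\iint\prod(x+y)^{-\kappa\kappa'}\,d\varrho(u)d\varrho(v).\tag{20}$$
Here $(x,\kappa)$ and $(y,\kappa')$ run over the two lists in (19), with their shifts multiplied by $L$.

**Step 3: the limit for $U(N)$.** Replace $L$ by $N$ in the lists, and put
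$$Z(\boldsymbol\alpha,\boldsymbol\beta)=\prod(1-e^{-\alpha-\beta})^{-\kappa\kappa'},\qquad\Delta^*(z)=\det(1-zU^*).$$
We use the Ratios Theorem [CS2, Theorem 2]. Suppose all exponents are $\pm1$, the denominator shifts have positive real part, and each list has at most $N$ of them. Then
$$\int_{U(N)}\prod\Delta(e^{-\alpha})^\kappa\prod\Delta^*(e^{-\beta})^{\kappa'}dU=\sum_\sigma e^{-N\ell(\sigma)}Z(\boldsymbol\alpha^\sigma,\boldsymbol\beta^\sigma).$$

Let $\mathcal R_U$ be the product of ratios in (5) for $F=F_U$. We claim that, as power series in $x=e^{-\alpha_0}$ and $y=e^{-\beta_0}$,
$$\int\Delta(x)^k\Delta^*(y)^k\mathcal R_U\,dU\equiv\sum_\sigma e^{-\ell_\sigma}Z\big((\alpha_0,k)\cup\boldsymbol\alpha^\sigma,(\beta_0,k)\cup\boldsymbol\beta^\sigma\big)\tag{21}$$
modulo terms of total degree at least $N$.

The coefficients are polynomials in $k$, so we may take $k$ to be a positive integer. Apply the Ratios Theorem with extra numerators $\Delta(\tau x_j)$ and $\Delta^*(\tau y_j)$ for $j\le k$, where the $x_j,y_j$ are generic and $\tau\to0$.

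Suppose a swap selects $a$ new variables from the first list and $b$ from the second. Afterwards the first list has $b$ numerator variables of size $1/\tau$ and $r+a-b$ of size $1$. The second has $a$ and $r+b-a$ respectively. So $Z$ vanishes in $\tau$ to order at least
$$b(r+b-a)+a(r+a-b)+2ab-r(a+b)=a^2+b^2\ge0.$$
The prefactor is $O(\tau^{N(a+b)})$. Hence swaps with $a+b>0$ do not affect degrees below $N$. Setting all $x_j$ equal and all $y_j$ equal proves (21).

By (3),
$$\Phi_A(F_U)=\int_{\Re u=A+1}F_U(u)^kd\varrho(u)=\sum_j\varphi(j/N)e^{-Aj/N}[x^j]\Delta(x)^k.\tag{22}$$
Since $2\eta<1$, (21) shows that $\int W(F_U)dU$ is given by the double integral in (19), with $Z$ and $e^{-\ell_\sigma}$ in place of $\mathcal D$ and $w_\sigma$. The function $(1-e^{-w/N})^{-1}$ has the asymptotic and the bounds used in Step 2. So $N^{-k^2}\int W(F_U)dU$ also tends to the right side of (20).

Propositions 4 and 6 now apply to any sequences $T_n,N_n\to\infty$. The two normalized averages of $H$ are bounded, and their difference tends to zero along every such pair of sequences. Hence both converge, to the same limit. By (8) we may replace $F_t$ by $\zeta(s+\cdot/L)$. ∎

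## 5. Proof of Corollary 2

Dyadic summation passes from $[T,2T]$ to $[0,T]$.

(i) Take $H(F)=|F(0)|^{2k}$. The matrix limit is $G(1+k)^2/G(1+2k)$ by [KS1].

(ii) For ζ, take $H(F)=\prod|F^{(n_j)}(0)|^{2h_j}$. For $\mathcal Z=e^{i\vartheta}\zeta$, apply the same functional to $e^{u/2}F(u)$. This is justified by (8), since $i\vartheta(t-iu/L)-i\vartheta(t)\to u/2$ locally uniformly. The matrix limits are the stated constants divided by $\mathfrak a_k$, by [AGKW, Theorem 1.4].

Suppose one of these limits is zero. Let $m$ be the measure in (6) for case (U), which is nonzero by (i). The law of $F_U$ is invariant under vertical translation. So for $m$-almost every $\xi$, the relevant product of derivatives vanishes on $i\mathbb Q$. Then $\xi$ or $e^{u/2}\xi$, respectively, is a polynomial. The first contradicts the relation $|\xi(-x)|=e^x|\xi(x)|$, inherited from $F_U$. The second contradicts (7).

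(iii) Let $w\ge0$ be continuous and supported in $|u|<1$, with $\int w(iy)dy=1$. Take $R=10$ and
$$H(F)=\sum_{F(u)=0}w(u)|F'(u)|^{2k},\qquad H(0)=0.$$
By Hurwitz's theorem, $H$ is continuous at every $F\ne0$. If $F$ has $n$ zeros in the unit disc, dividing them out gives $\|F\|_2\le3^{-n}\|F\|_{10}$. Hence $H(F)\ll\|F\|_{10}^{2k}$, and $H$ is continuous at $0$ too.

For ζ, the integral of $H$ over $[T,2T]$ is
$$L^{-2k-1}\sum_{T<\gamma\le2T}|\zeta'(\tfrac12+i\gamma)|^{2k}+O(T^\varepsilon).$$
By rotation invariance, the Haar average of $H$ is $(2\pi)^{-1}N^{-2k-1}\,\mathbb E\sum_{\Delta(z)=0}|\Delta'(z)|^{2k}$. By [HKO], the last expectation is asymptotic to $N^{k(k+2)+1}G(2+k)^2/G(3+2k)$. ∎

## 6. Proof of Theorem 3

Put $N=2g$, $M=N^{2k^2+k}$ and $\eta=1/100$. We call a quantity *negligible* if it is $O(e^{O(N)}q^{-cN})$ for some fixed $c>0$. Such a quantity tends to $0$ as $\min(q,g)\to\infty$.

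### 6.1 Characters

Give $p_l=\operatorname{Tr}U^l$ degree $l$. Let $\mathrm{sp}_\lambda\in\mathbb C[p_1,p_2,\dots]$ be the universal symplectic characters [KT]. Each has degree $|\lambda|$. If $\lambda$ has at most $g$ parts, then $\mathrm{sp}_\lambda$ is the character of the irreducible representation $V_\lambda$ of $USp(2g)$.

The absolute values of the coefficients of $\mathrm{sp}_\lambda$ sum to $e^{O(|\lambda|)}$. Indeed, $\mathrm{sp}_\lambda$ is a signed sum of skew Schur functions $s_{\lambda/\mu}$, Littlewood–Richardson coefficients are at most $2^{|\lambda|}$, and the power-sum coefficients of a Schur function have modulus at most $1$.

For a class function $f=\sum c_\lambda(f)\,\mathrm{sp}_\lambda$ on $USp(2g)$, put $\|f\|=\sum|c_\lambda(f)|\dim V_\lambda$. This norm is submultiplicative.

*Large characters.* Let $\beta_n$ be the braid group, with $n=2g+1$. We use three results.

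1. The trace formula and Deligne's bounds give $q^{-n}|\sum_d\mathrm{sp}_\lambda(\Theta_d)|\le\sum_iq^{-i/2}\dim H_i(\beta_n,V_\lambda)$. The total dimension of these groups is at most $4^g\dim V_\lambda$ [BDPW, §11.3].
2. $H_i(\beta_n,V_\lambda)\cong H_i(\beta_\infty,V_\lambda)$ for $i\le(n-35)/34$ and all $\lambda$ [MPPRW].
3. $H_i(\beta_\infty,V_\lambda)=0$ for $i<c_0|\lambda|$, with an absolute constant $c_0>0$ [BDPW, Theorem 7.0.2].

Together they give, for large $g$ and an absolute $c>0$,
$$E_d\,\mathrm{sp}_\lambda(\Theta_d)\ll4^gq^{-cg}\dim V_\lambda\qquad(|\lambda|>g/5).\tag{23}$$

*Short polynomials.* Let $\mathbb E$ be the model defined like $\mathbb E'$, except that $X_\varpi$ vanishes with probability $1/(q^{\deg\varpi}+1)$. In either model, extend $X$ multiplicatively and define $p_l$ by (15).

Write $\mu^2(d)=\sum_{a^2\mid d}\mu(a)$ and use exact equidistribution of $d/a^2$ modulo $f$ when $\deg(d/a^2)\ge\deg f$. This gives
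$$E_d\chi_d(f)=\mathbb EX_f+O(q^{(\deg f-n)/2}).$$
Consequently, if $\Pi\in\mathbb C[p_1,p_2,\dots]$ has degree at most $g/3$ and absolute coefficient sum $e^{O(N)}$, then
$$E_d\Pi=\mathbb E\,\Pi+\text{negligible}.\tag{24}$$

*Generating functions.* For sequences $t=(t_l)$ and $s=(s_l)$, put
$$\mathbf e(t)=\exp\Big(-\sum\frac{t_lp_l}l\Big),\qquad\Omega(t)=\exp\sum\frac{t_l^2+t_{2l}}{2l},\qquad(t,s)=\sum\frac{t_ls_l}l.$$
The ratio $\mathcal A_q(t)=\mathbb E\,\mathbf e(t)/\Omega(t)$ is initially defined for rapidly decaying $t$. For fixed $K$ and large $q$, it extends holomorphically to the region $|t_l|\le Kq^{l/8}$, and there
$$\mathcal A_q(t)=1+O_K(q^{-1/4}).\tag{25}$$
To see this, note that a prime of degree $l$ contributes
$$\log\mathbb E\exp\sum_{m\ge1}\frac{t_{ml}X_\varpi^m}{mq^{ml/2}}=\frac{t_l^2+t_{2l}}{2q^l}+O(q^{-3l/2}),$$
because $X_\varpi$ is symmetric. There are $q^l/l+O(q^{l/2})$ such primes, so degree $l$ contributes $O(q^{-l/4})$ to $\log\mathcal A_q$.

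For finite tuples $x,y$, let $s(x,y)_l=\sum x_i^l-\sum y_j^l$. Then
$$\mathbf e(s(x,y))=\mathcal R_{x,y}:=\frac{\prod\Delta(x_i)}{\prod\Delta(y_j)},\qquad \Omega(s(x,y))=Z(x,y):=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_{i\le j}(1-x_ix_j)\prod_{i<j}(1-y_iy_j)}.$$
Let $S_\lambda(x,y)$ be the Schur function evaluated at the power sums $-s(x,y)_l$. It is homogeneous of degree $|\lambda|$. The identities of Littlewood and Cauchy [KT] read, as power series,
$$\mathcal R_{x,y}=Z(x,y)\sum_\lambda S_\lambda(x,y)\,\mathrm{sp}_\lambda,\qquad e^{(s(x,y),s(w,\emptyset))}=\sum_\lambda S_\lambda(x,y)S_\lambda(w,\emptyset).\tag{26}$$

For $\epsilon_i=\pm1$, write $x^\epsilon=(x_i^{\epsilon_i})$ and $\gamma_\epsilon=\prod x_i^{g(1-\epsilon_i)}$. The symplectic Ratios Theorem [CFZ, §4] states that
$$\int_{USp(2g)}\mathcal R_{x,y}\,dU=\sum_\epsilon\gamma_\epsilon Z(x^\epsilon,y)$$
when $y$ has at most $g$ entries, all in the open unit disc.

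Let $x$ and $y$ have the same length, and adjoin $g$ numerator variables $\tau w_j$ with $w$ generic. Terms that invert one of the new variables are $O(\tau^N)$, since $Z$ stays bounded as $\tau\to0$. Divide by $Z(\tau w,\emptyset)$ and use (26). The $S_\lambda(w,\emptyset)$ with $|\lambda|\le g$ are linearly independent, so
$$c_\lambda(\mathcal R_{x,y})=\sum_\epsilon\gamma_\epsilon Z(x^\epsilon,y)S_\lambda(x^\epsilon,y)\qquad(|\lambda|\le g).\tag{27}$$

### 6.2 Two truncations

On $USp(2g)$, both $F_U(a)$ and $\Phi=\Phi_A(F_U)$, as given by (22), are real. After relabelling,
$$W=\Phi^2\prod_{j=1}^rF_U(a_j)/F_U(1)$$
with distinct $a_j\in(0,1)$. To use (23), we approximate $W$ by a function of norm $e^{O(N)}$.

Fix $B\ge1$ and a smooth $\nu:\mathbb R\to[0,1]$ supported in $[-1,1]$, with $\nu(0)=1$. Write $\nu(y)=\int\hat\nu(v)e^{ivy}dv$.

*The ratios.* Put
$$f_a=\int\frac{F_U(a-iv/B)}{F_U(1-iv/B)}\hat\nu(v)\,dv=\sum_j\nu\Big(\frac j{BN}\Big)[z^j]\frac{\Delta(e^{-a/N}z)}{\Delta(e^{-1/N}z)}.$$
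By (12), $F_U(a+u)/F_U(1+u)$ is bounded by $e$ on $\Re u>-a$. Cauchy's estimate gives $f_a=F_U(a)/F_U(1)+O(1/B)$, uniformly in $U$ and $N$.

In norm, the coefficients of $\Delta$ and $1/\Delta$ are majorized by those of $(1+z)^N$ and $(1-z)^{-N}$. Evaluating at $z=1/2$ shows that $f=\prod_jf_{a_j}$ has $\|f\|=e^{O(N)}$.

*The factor $\Phi$.* Put $h_l=(l/N)\log(eN/l)$ for $l\le N$. The identity $z\Delta'/\Delta=-\sum p_lz^l$ and the same majorants at $z=l/N$ give $\|p_l\|\le e^{4Nh_l}$ for $l\le N/2$.

By (22), $\Phi$ is a polynomial in the $p_l$ of degree at most $\eta N$, with absolute coefficient sum $O(N^k)$. Define $\tilde\Phi$ by multiplying each monomial $\prod p_{l_i}$ in it by $\nu(B^{-1}\sum h_{l_i})$. Each surviving monomial has norm at most $e^{4BN}$, so $\|\tilde\Phi\|=e^{O(N)}$.

Let $t(w,v)_l=kw^le^{ivh_l}$ for $l\le N$, and $t(w,v)_l=0$ otherwise. Then
$$\tilde\Phi=\iint\mathbf e\big(t(e^{-u/N},v/B)\big)\,d\varrho(u)\,\hat\nu(v)\,dv\qquad(\Re u=A+1).\tag{28}$$
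The same formula with $0$ in place of $v/B$ gives $\Phi$.

For $|w|\le1$ and $|\Im v|\le1$ we have $|t_l|\le k(1+2h_l)$, and $\sum h_l/l\ll1$. So (15) and (16) give $\mathbb E'|\mathbf e(t(w,v))|^2\ll M$. By Cauchy's estimate, $v\mapsto\mathbf e(t(w,v))$ is Lipschitz from $\mathbb R$ to $L^2(\mathbb E')$, with constant $O(M^{1/2})$. Hence
$$\mathbb E'\Phi^2\ll M,\qquad\mathbb E'(\Phi-\tilde\Phi)^2\ll M/B^2.$$
These are nonnegative polynomials of degree at most $N$. By the positivity argument of Section 3, the same bounds hold for $E_d$. Therefore
$$E_dW=E_d[\tilde\Phi^2f]+O(M/B),\tag{29}$$
with an implied constant independent of $B$, $q$ and $g$.

### 6.3 The main term

The polynomial $\tilde\Phi^2$ has degree at most $g/25$, and tensoring with the standard representation changes $|\lambda|$ by one. So if $|\lambda|>g/4$, every constituent of $\tilde\Phi^2\mathrm{sp}_\lambda$ has size greater than $g/5$. By (23), (24) and the norm bounds,
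$$E_d[\tilde\Phi^2f]=\sum_{|\lambda|\le g/4}c_\lambda(f)\,\mathbb E[\tilde\Phi^2\mathrm{sp}_\lambda]+\text{negligible}.\tag{30}$$

The function $f$ is the integral of $\mathcal R_{x,y}$ against $\prod\hat\nu(v_j)dv_j$, where
$$x_j=e^{-(a_j-iv_j/B)/N},\qquad y_j=e^{-(1-iv_j/B)/N}.$$
Insert (27) into (30). By (26), the resulting sum over $\lambda$ is the Taylor polynomial of degree $\lfloor g/4\rfloor$ of
$$\Psi(x,y)=\mathbb E[\tilde\Phi^2\mathcal R_{x,y}]/Z(x,y),$$
evaluated at $(x^\epsilon,y)$. We now show that this polynomial may be replaced by $\Psi$.

Put $t=t(w,v/B)+t(w',v'/B)$ and $s=s(x,y)$. For small $x,y$,
$$\mathbb E[\mathbf e(t)\mathcal R_{x,y}]/Z(x,y)=\Omega(t)\,e^{(t,s)}\mathcal A_q(t+s).\tag{31}$$
To obtain $\Psi$, take a combination with bounded weights of the coefficients of $w^jw'^{j'}$ in (31), for $j,j'\le\eta N$, and integrate against $\hat\nu(v)\hat\nu(v')$.

By (25), the right side of (31) is holomorphic and bounded for $|x_j|,|y_j|\le q^{1/8}$ and $|w|,|w'|\le\frac12q^{-1/8}$. Thus $\Psi$ extends to $|x_j|,|y_j|\le q^{1/8}$, where it is bounded by $e^{O(N)}q^{g/200}$. At points with coordinates of modulus at most $2$, its Taylor tail beyond degree $g/4$ is at most $e^{O(N)}q^{g/200-g/32}$. This is negligible.

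Using (28), we conclude that, up to a negligible error,
$$E_d[\tilde\Phi^2f]=\sum_\epsilon\int\gamma_\epsilon Z(x^\epsilon,y)\,\Omega(t)\,e^{(t,s)}\mathcal A_q(t+s).\tag{32}$$
Now $s=s(x^\epsilon,y)$, $w=e^{-u/N}$ and $w'=e^{-u'/N}$. The integral is against $d\varrho(u)\,d\varrho(u')$, and against $\hat\nu$ in each of $v,v',v_1,\dots,v_r$.

Only $\mathcal A_q$ depends on $q$. With $V=1+\max|v_j|$, the other factors satisfy the following bounds.

* $|\gamma_\epsilon|\le1$.
* $\Omega(t)\ll M$, since $|t_l|\le2k$ and $t_l=0$ for $l>N$.
* $Z(x^\epsilon,y)\ll V^{r^2}$. Its $r^2$ numerator factors are $\ll V/N$. Its $r^2$ denominator factors are $\gg1/N$, because the $a_j$ are positive and distinct.
* $e^{(t,s)}\ll V^{O(1)}$, since $s_l\ll\min(1,Vl/N)$ for $l\le N$.

The absolute integral of these factors is therefore $O(M)$. By (25), replacing $\mathcal A_q$ by $1$ in (32) costs $O(Mq^{-1/4})$. With (29), this gives
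$$E_dW=\mathcal I(g,B)+o(M)+O(M/B)\qquad\text{as }\min(q,g)\to\infty,\tag{33}$$
where $\mathcal I(g,B)$ does not depend on $q$.

### 6.4 Conclusion

Let $q_n,g_n\to\infty$. For fixed $g$, the classes $\Theta_d$ equidistribute in $USp(2g)$ as $q\to\infty$ [KaS]. So we can choose $q_n'\ge n$ such that the average of $H$ in the family $(q_n',g_n)$ is within $1$ of its Haar average.

The families $(q_n,g_n)$ and $(q_n',g_n)$ are tame by Proposition 6. Letting $B\to\infty$ in (33) shows that they satisfy the hypothesis of Proposition 4. Their averages of $H$ therefore differ by $o(M)$. ∎
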